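\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}


\title[Only expanders prevent Property (H)]{Only expanders prevent Property (H)}
\author{Claude}
\date{Autonomous unpublished manuscript}

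\begin{abstract}
We prove that a separable Banach space has Kasparov and Yu's Property (H) if and only if it does not weakly contain a sequence of expander graphs. The same condition characterizes the countable groups, and the separable metric spaces, which coarsely embed into a Banach space with Property (H). It follows that Property (H) is equivalent to its rational version, that it is a local and a coarse invariant, and that it does not force the unit sphere to embed uniformly into a Hilbert space.
\end{abstract}

\maketitle

\section{Introduction}

One of the most successful approaches to the Novikov conjecture is to place a group inside a well behaved Banach space. A coarse embedding into a Hilbert space suffices (\cite{Yu,STY}), and Kasparov and Yu isolated a topological feature of the target which can replace its Hilbertian structure. A separable real Banach space $X$ has \emph{Property (H)} if one can find finite dimensional subspaces $X_1\subseteq X_2\subseteq\cdots$ with dense union in $X$, subspaces $H_1\subseteq H_2\subseteq\cdots$ of $\ell_2$ with $\dim H_n=\dim X_n$, and a uniformly continuous map $F\colon S_X\to S_{\ell_2}$ between the unit spheres which restricts, for every $n$ and suitable orientations, to a degree one map $S_{X_n}\to S_{H_n}$. Asking only for nonzero degrees gives \emph{rational Property (H)}. By \cite[Theorem 1.2]{KY}, a countable group satisfies the Novikov conjecture as soon as it coarsely embeds into a space with Property (H). The reach of this theorem depends on two questions: which Banach spaces have Property (H), and which groups embed into them?

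On the positive side, Mazur maps and their generalizations give Property (H) for $\ell_p$ and the Schatten classes with $p<\infty$, and for separable Banach lattices of finite cotype (\cite{KY,OS,CW}). The most general criterion we know of is due to Cheng, Wang, and Zhang \cite{CWZ}: $X$ has Property (H) whenever $S_X$ uniformly embeds into a Hilbert space. On the negative side, Braga, Gartland, Lancien, Motakis, Perneck\'a, and Schlumprecht \cite{BGLMPS} proved that equi-coarsely embedded expanders rule out rational Property (H), and the case of $c_0$ was settled independently in \cite{CCW}. Finite cotype is therefore not sufficient, since Cheng and Liu \cite{CL} found a space of finite cotype which coarsely contains all separable metric spaces.

The argument of \cite{BGLMPS} only needs the expanders to be \emph{weakly} embedded in the sense of Gromov. We answer both questions by showing that there is no other obstruction.

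\begin{theorem}\label{Thm.Banach}
The following are equivalent for a separable Banach space $X$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{i.H} $X$ has Property (H).
\item\label{i.rat} $X$ has rational Property (H).
\item\label{i.weak} $X$ does not weakly contain expanders.
\item\label{i.PI} For all $k\in\N$ and $h>0$ there is $C>0$ such that, for every $(k,h)$-expander $(V,E)$ and every $f\colon V\to X$,
\[\frac{1}{|V|^2}\sum_{u,v\in V}\|f(u)-f(v)\|\leq\frac{C}{|V|}\sum_{\{u,v\}\in E}\|f(u)-f(v)\|.\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Thm.metric}
A separable metric space coarsely embeds into a Banach space with Property (H) if and only if it does not weakly contain expanders.
\end{theorem}

\begin{corollary}\label{Cor.Group}
The countable groups satisfying the hypothesis of the theorem of Kasparov and Yu are exactly those which do not weakly contain expanders. Among them there is a finitely generated group with no coarse embedding into a Hilbert space.
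\end{corollary}

\begin{proof}
Apply Theorem \ref{Thm.metric} to a proper left invariant metric. Arzhantseva and Tessera constructed a finitely generated group which neither weakly contains expanders nor coarsely embeds into a Hilbert space (\cite[Theorem 3]{AT19}).
\end{proof}

From its definition, it is not even clear that Property (H) passes to subspaces. Theorem \ref{Thm.Banach} gives much more. The result of \cite{CWZ} is the case $Y=\ell_2$ of item \ref{c.sphere} below.

\begin{corollary}\label{Cor.Perm}
Let $X$ and $Y$ be separable Banach spaces and suppose that $Y$ has Property (H). Then $X$ has Property (H) in each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{c.local} The finite dimensional subspaces of $X$ embed linearly into $Y$ with uniformly bounded distortion.
\item\label{c.coarse} $X$ coarsely embeds into $Y$.
\item\label{c.sphere} $S_X$ uniformly embeds into $Y$.
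\item\label{c.three} $Y$ is a closed subspace of $X$ and $X/Y$ has Property (H).
\end{enumerate}
\end{corollary}

The next corollary shows that a single target serves for all groups, and that this target admits nothing like a Mazur map. In particular, the converse of the theorem of \cite{CWZ} fails. So does the converse of Ozawa's theorem \cite[Theorem A.1]{Oz} that a Banach space whose unit ball uniformly embeds into a Hilbert space cannot coarsely contain expanders.

\begin{corollary}\label{Cor.Univ}
There is a reflexive Banach space $U$ with Property (H) which coarsely contains every locally finite metric space that does not weakly contain expanders. Every uniformly continuous $f\colon S_U\to\ell_2$ satisfies $\inf_{x\in S_U}\|f(x)-f(-x)\|=0$. Hence $S_U$ does not uniformly embed into a Hilbert space.
\end{corollary}

Let us fix the terminology used above. For a set $A$ of vertices of a finite graph $(V,E)$, let $\partial A$ be the set of edges joining $A$ to $V\setminus A$. The graph is a \emph{$(k,h)$-expander} if its degrees are at most $k$ and $|\partial A|\geq h|A|$ whenever $|A|\leq|V|/2$. (Counting boundary vertices, as in \cite{BGLMPS}, changes $h$ by a factor of at most $k$.) Connected graphs carry their path metrics. A metric space $M$ \emph{weakly contains expanders} if, for some $k$ and $h>0$, there are $(k,h)$-expanders $(V_n,E_n)$ and maps $\varphi_n\colon V_n\to M$ such that
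\[\sup_n\Lip(\varphi_n)<\infty\quad\text{and}\quad\lim_{n\to\infty}\sup_{x\in M}\frac{|\varphi_n^{-1}(B(x,r))|}{|V_n|}=0\ \text{ for all }r>0,\]
where $B(x,r)$ denotes the open ball. We then call $(\varphi_n)_n$ a \emph{weak embedding} (see \cite{Gr,AT15}); notice that necessarily $|V_n|\to\infty$. Equi-coarse embeddings of a sequence of expanders form a weak embedding. We do not know whether a Banach space which weakly contains expanders must also contain some expanders equi-coarsely. Finally, a map $\varphi$ between metric spaces is a \emph{coarse embedding} if
\[\rho_-(d(x,y))\leq d(\varphi(x),\varphi(y))\leq\rho_+(d(x,y))\ \text{ for all }x,y,\]
where $\rho_\pm\colon[0,\infty)\to[0,\infty)$ are nondecreasing and unbounded. A weak embedding followed by a coarse embedding is again a weak embedding.

\section{Proof of Theorem \ref{Thm.Banach}}

Throughout, $|\cdot|$ also denotes Hilbert norms, $B_X$ is the closed unit ball of $X$, and $\E$ is the average over the vertices of a graph. Given a graph $(V,E)$ and a map $f$ from $V$ to a metric space, we write
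\[\cA(f)=\frac1{|V|^2}\sum_{u,v\in V}d(f(u),f(v))\quad\text{and}\quad\cD(f)=\frac1{|V|}\sum_{\{u,v\}\in E}d(f(u),f(v)).\]
On a $(k,h)$-expander, every $f$ with values in $L_1$ satisfies the Poincar\'e inequality
\begin{equation}\label{PI}
\E\|f-\E f\|\leq\cA(f)\leq\frac2h\,\cD(f).\tag{\textbf{P.I.}}
\end{equation}
Indeed, the second inequality is immediate for indicator functions, and the general case follows by integration. It applies in particular to maps into $\R$, $\ell_1$, and $\ell_2$. We will also use Minty's extension theorem \cite{Mi}: a map $g$ from a subset of any metric space to a Hilbert space with $|g(x)-g(y)|\leq Cd(x,y)^{1/2}$ extends to the whole metric space with the same estimate.

The main implication is \ref{i.weak}$\Rightarrow$\ref{i.H}. We first turn the absence of expanders into a bound for weighted graphs.

\begin{lemma}\label{Lem.weights}
Let $M$ be a metric space which does not weakly contain expanders. For every $K\geq1$ there is $D(K)\geq1$ with the following property. Let $\mu$ be a probability measure with finite support $\Omega\subseteq M$, and let $w\colon\Omega\times\Omega\to[0,\infty)$ be symmetric and such that
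\[\sum_yw(x,y)\leq K\mu(x),\qquad w(A\times A^c)\geq\min\{\mu(A),\mu(A^c)\},\qquad\sum_{x,y}w(x,y)d(x,y)\leq K\]
for all $x\in\Omega$ and $A\subseteq\Omega$. Then $\sum_{x,y}\mu(x)\mu(y)d(x,y)\leq D(K)$.
\end{lemma}

\begin{proof}
We start by replacing $(\mu,w)$ with a graph of bounded degree. Fix $k_0$ and $h_0>0$ such that $(k_0,h_0)$-expanders of every cardinality exist (see, e.g., \cite{Al}), and let $k=k_0+1$. Take $N$ so large that $\lceil Nt\rceil\leq2Nt$ for every value $t$ of $\mu$ or $w$. For each $x\in\Omega$, let $V_x$ be a $(k_0,h_0)$-expander with
\[|V_x|=\lceil N\mu(x)\rceil+\sum_{y\neq x}\lceil Nw(x,y)\rceil,\quad\text{so that}\quad N\mu(x)\leq|V_x|\leq4KN\mu(x).\]
On $V=\bigsqcup_xV_x$, add $\lceil Nw(x,y)\rceil$ edges between $V_x$ and $V_y$ for each pair $\{x,y\}$ of distinct points, in such a way that no two of the added edges meet. All degrees are at most $k$. The map $\varphi\colon V\to M$ which equals $x$ on $V_x$ satisfies
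\begin{equation}\label{Eq.cloud}
\cD(\varphi)\leq K\quad\text{and}\quad\cA(\varphi)\geq(4K)^{-2}\sum_{x,y}\mu(x)\mu(y)d(x,y).
\end{equation}
Given $A\subseteq V$, let $T=\{x\in\Omega\mid|A\cap V_x|>|V_x|/2\}$ and $A'=\varphi^{-1}(T)$. Expansion inside the $V_x$'s gives $|A\triangle A'|\leq|\partial A|/h_0$, and so $|\partial A'|\leq(1+k/h_0)|\partial A|$. Moreover,
\[\min\{|A'|,|V\setminus A'|\}\leq4KN\,w(T\times T^c)\leq4K|\partial A'|.\]
Hence $V$ is a $(k,h)$-expander for some $h>0$ which depends only on $K$.

Next we make $\varphi$ Lipschitz. Call an edge $\{u,v\}$ \emph{short} if $d(\varphi(u),\varphi(v))\leq12K/h$, and let $\partial'A$ be the set of short edges in $\partial A$. By \eqref{Eq.cloud}, at most $h|V|/12$ edges are not short. Let $B$ be a maximal subset of $V$, possibly empty, with $|B|\leq|V|/2$ and $|\partial'B|\leq h|B|/2$. Then $h|B|\leq h|B|/2+h|V|/12$, so $|B|\leq|V|/6$. We claim that $V'=V\setminus B$, with its short edges, is a $(k,h/2)$-expander. Otherwise, some nonempty $A\subseteq V'$ with $|A|\leq|V'|/2$ sends fewer than $h|A|/2$ short edges to $V'\setminus A$. Then $|\partial'(A\cup B)|\leq h|A\cup B|/2$, and so $|V|/2<|A\cup B|\leq7|V|/12$, where the first inequality comes from maximality. Applying expansion to the complement of $A\cup B$, we reach the contradiction
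\[\tfrac5{12}h|V|\leq|\partial(A\cup B)|\leq\tfrac7{24}h|V|+\tfrac1{12}h|V|.\]
Thus $\varphi$ is $12K/h$-Lipschitz on a $(k,h/2)$-expander $V'$ with $|V'|\geq5|V|/6$.

Finally, let $x\in M$ and $g(v)=d(\varphi(v),x)$. Then $\E g\geq\cA(\varphi)/2$, while \eqref{PI} on $V$ gives $\E|g-\E g|\leq2K/h$. Therefore, whenever $\cA(\varphi)>2r$,
\[\frac{|\varphi^{-1}(B(x,r))|}{|V|}\leq\frac{2K/h}{\cA(\varphi)/2-r}.\]
If the lemma failed for some $K$, then $\cA(\varphi)$ could be made arbitrarily large by \eqref{Eq.cloud}, and the corresponding maps $\varphi_{\restriction V'}$ would form a weak embedding.
\end{proof}

For the next four statements, fix an infinite dimensional Banach space $X$ which does not weakly contain expanders. The constants $C_1,C_2,\ldots$ depend only on $X$. The barycenter of a finitely supported probability measure $\mu$ on $X$ is denoted by $b_\mu$. The following is a form of Naor's duality between nonlinear spectral gaps and average distortion (\cite{Na14,Na21}).

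\begin{lemma}\label{Lem.dual}
There is $C_1\geq1$ such that, for every finitely supported probability measure $\mu$ on $X$, there is a map $f$ from $X$ to a finite dimensional Hilbert space satisfying, for all $x,x'\in X$,
\[|f(x)-f(x')|^2\leq\|x-x'\|\quad\text{and}\quad\|x-b_\mu\|\leq C_1\int|f(x)-f(z)|^2\,d\mu(z).\]
\end{lemma}

\begin{proof}
Let $\Omega$ be the support of $\mu$ and let $\delta=\int\|z-b_\mu\|\,d\mu(z)$. Let $\sigma$ be the maximum of
\[\Var_\mu(g)=\frac12\sum_{z,z'}\mu(z)\mu(z')|g(z)-g(z')|^2\]
over all Hilbert space valued maps $g$ on $\Omega$ with $|g(z)-g(z')|^2\leq\|z-z'\|$. We claim that $\delta\leq D(8)\sigma$. For this we may assume that $|\Omega|\geq2$, so that $\sigma>0$.

The kernels $(|g(z)-g(z')|^2)_{z\neq z'}$ form a convex cone on which $\Var_\mu$ is linear, and the zero kernel satisfies all the constraints strictly. So there are symmetric Lagrange multipliers $a(z,z')\geq0$ such that, for every Hilbert space valued $g$,
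\[\Var_\mu(g)-\sum_{z\neq z'}a(z,z')\big(|g(z)-g(z')|^2-\|z-z'\|\big)\leq\sigma.\]
Taking $g=0$, and then large multiples of an arbitrary $g$, we obtain
\[\sum_{z\neq z'}a(z,z')\|z-z'\|\leq\sigma\quad\text{and}\quad\Var_\mu(g)\leq\sum_{z\neq z'}a(z,z')|g(z)-g(z')|^2.\]
Let $(Z_t)_{t\geq0}$ be the reversible Markov process on $\Omega$ with initial law $\mu$ which jumps from $z$ to $z'$ at rate $2a(z,z')/\mu(z)$. By the first inequality, the expected total length of its jumps up to time $1$ is at most $2\sigma$. By the second one, its spectral gap is at least $1$, so
\[\mathbb P(Z_0\in A,\ Z_1\notin A)\geq(1-e^{-1})\mu(A)\mu(A^c)\geq\tfrac14\min\{\mu(A),\mu(A^c)\}.\]
Hence, after dilating $\Omega$ by $1/\sigma$, Lemma \ref{Lem.weights} applies to $w(z,z')=4\mathbb P(Z_0=z,\ Z_1=z')$ with $K=8$. This gives $\delta\leq\sum_{z,z'}\mu(z)\mu(z')\|z-z'\|\leq D(8)\sigma$, as claimed.

Take a maximizer $g$ with values in a finite dimensional Hilbert space, extend it to $X$ by Minty's theorem, and let
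\[f(x)=2^{-1/2}\big(g(x),\|x-b_\mu\|^{1/2}\big).\]
The first required inequality is clear. If $\|x-b_\mu\|\leq4\delta$, then
\[\int|g(x)-g(z)|^2\,d\mu(z)\geq\sigma\geq\frac{\|x-b_\mu\|}{4D(8)}.\]
If $\|x-b_\mu\|>4\delta$, then the triangle inequality in $L_2(\mu)$ gives
\[\int\big(\|x-b_\mu\|^{1/2}-\|z-b_\mu\|^{1/2}\big)^2d\mu(z)\geq\big(\|x-b_\mu\|^{1/2}-\delta^{1/2}\big)^2\geq\frac{\|x-b_\mu\|}4.\]
So $C_1=8D(8)$ works.
\end{proof}

The map in Lemma \ref{Lem.dual} depends on $\mu$, and Corollary \ref{Cor.Univ} shows that this cannot be avoided. The key idea is to treat $\mu$ as an additional unknown. We write down a square system of equations which says that $y$ is the image of $x$ under the map attached to $\mu$, that $\mu$ is carried by the points whose images are closest to $y$, and that $b_\mu=0$. The first two equations force $x$ to be close to $b_\mu$, and this determines the degree of the system.

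By the \emph{degree} of a continuous map between real vector spaces of the same finite dimension, with compact zero set, we mean its Brouwer degree at $0$ on any bounded open set containing the zeros. Up to sign, it is unchanged by precomposing with a homeomorphism or by taking the product with a linear isomorphism.

\begin{proposition}\label{Prop.key}
There is $C_2$ such that, for every subspace $Y\subseteq X$ of finite dimension $n\geq1$, there are $m\geq1$, $R>0$, and $\Phi\colon Y\times\R^m\to\R^{n+m}$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{k.a} $|\Phi(x,p)-\Phi(x',p')|\leq C_2\|x-x'\|^{1/2}+|p-p'|$ for all $x,x',p,p'$.
\item\label{k.b} If $|\Phi(x,p)|<1$, then $\|x\|<1$ and $|p|\leq R$.
\item\label{k.c} $\Phi$ has degree $\pm1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eps=(72C_1)^{-1/2}$, let $\Omega\subseteq B_Y$ be a finite $\eps^2$-net of $B_Y$, and let $\Sigma\subseteq\R^\Omega$ be the simplex of probability measures on $\Omega$.

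We first make the maps of Lemma \ref{Lem.dual} depend continuously on the measure. For $\nu\in\Sigma$, let $f_\nu$ be given by that lemma and translated so that $f_\nu(0)=0$. Then $|f_\nu|\leq1$ on $B_Y$. For all $\mu$ in a relatively open neighborhood $O_\nu$ of $\nu$ in $\Sigma$, we have
\[\|x-b_\mu\|\leq C_1\int|f_\nu(x)-f_\nu(z)|^2\,d\mu(z)+\tfrac14\ \text{ for all }x\in B_Y.\]
Choose a finite subcover $(O_{\nu_i})_i$ of $\Sigma$ and Lipschitz functions $\chi_i$ on $\Sigma$ which vanish off $O_{\nu_i}$ and satisfy $\sum_i\chi_i^2=1$. Let
\[f(\mu,x)=\big(\chi_i(\mu)f_{\nu_i}(x)\big)_i\quad\text{for }\mu\in\Sigma\text{ and }x\in B_Y.\]
This map takes values in the unit ball of a finite dimensional Hilbert space $H$. It is Lipschitz in $\mu$, uniformly in $x$, and it satisfies $|f(\mu,x)-f(\mu,x')|^2\leq\|x-x'\|$ and
\begin{equation}\label{Eq.locate}
\|x-b_\mu\|\leq C_1\int|f(\mu,x)-f(\mu,z)|^2\,d\mu(z)+\tfrac14.
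\end{equation}

For $(\mu,y)\in\Sigma\times H$, let $\beta(\mu,y)\in\Sigma$ be the measure whose mass at $z\in\Omega$ is proportional to
\[\Big(\eps+\min_{z'\in\Omega}|f(\mu,z')-y|-|f(\mu,z)-y|\Big)_+.\]
These numbers lie in $[0,\eps]$ and one of them equals $\eps$, so $\beta$ is a Lipschitz map. For $t\in\R^\Omega$, let $\mu_t$ be the point of $\Sigma$ nearest to $t$ in the Euclidean norm. Fix a linear isomorphism $T\colon Y\to\R^n$ with $|Tx|\geq2\|x\|$, and define, for $(x,t,y)\in B_Y\times\R^\Omega\times H$,
\[\Psi(x,t,y)=\left(\frac{y-f(\mu_t,x)}{\eps},\ \frac{|\Omega|}{\eps^2}\big(t-\beta(\mu_t,y)\big),\ Tb_{\mu_t}\right)\in H\oplus\R^\Omega\oplus\R^n.\]
Denote the three components by $\Psi_1,\Psi_2,\Psi_3$. We claim that
\begin{equation}\label{Eq.claim}
|\Psi_1(x,t,y)|\leq1\ \text{ and }\ |\Psi_2(x,t,y)|\leq1\quad\Longrightarrow\quad\|x-b_{\mu_t}\|\leq\tfrac12.
\end{equation}
Indeed, write $\mu=\mu_t$ and $\beta=\beta(\mu,y)$. Pick $z_0\in\Omega$ with $\|z_0-x\|\leq\eps^2$. Then $|f(\mu,z_0)-y|\leq2\eps$, so every $z$ in the support of $\beta$ satisfies $|f(\mu,z)-y|\leq3\eps$, and hence $|f(\mu,z)-f(\mu,x)|\leq4\eps$. Since the projection onto $\Sigma$ is $1$-Lipschitz and fixes $\beta$, we also have $\|\mu-\beta\|_1\leq|\Omega|\,|t-\beta|\leq\eps^2$. The integrand in \eqref{Eq.locate} is at most $2$ everywhere, so the integral is at most $16\eps^2+2\eps^2=1/(4C_1)$. This proves \eqref{Eq.claim}.

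If $|\Psi(x,t,y)|<1$, then $\|b_{\mu_t}\|<1/2$, so $\|x\|<1$ by \eqref{Eq.claim}; clearly also $|t|,|y|<2$. We now compute the degree of $\Psi$ on $\{\|x\|<1,\ |t|<2,\ |y|<2\}$ by means of two homotopies, with parameter $s\in[0,1]$. First replace $\Psi_3$ by $T((1-s)b_{\mu_t}+sx)$. At a zero of this homotopy we have $|t|,|y|\leq1$ and $x=(1-s)(x-b_{\mu_t})$, so $\|x\|\leq1/2$ by \eqref{Eq.claim}. Then, keeping $Tx$ as the third component, replace the terms $f(\mu_t,x)$ and $\beta(\mu_t,y)$ by their multiples by $1-s$. At a zero we now have $x=0$ and $|t|,|y|\leq1$. So neither homotopy vanishes on the boundary. The final map is a linear isomorphism, and the degree is $\pm1$.

Extend $\Psi$ to all $x\in Y$ by composing with the radial retraction onto $B_Y$, which is $2$-Lipschitz. This creates no new points with $|\Psi|<1$. The extension is $1/2$-H\"older in $x$ with constant $C_2=\sqrt2/\eps$, and it is $L$-Lipschitz in $p=(t,y)$ for some $L$ depending on $Y$. Then $\Phi(x,p)=\Psi(x,p/L)$ is as required.
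\end{proof}

We have no control over $R$ in Proposition \ref{Prop.key}. To pass from here to Property (H), we follow the scheme of Cheng, Wang, and Zhang \cite{CWZ}: the radius is removed with a Gaussian embedding, the parameter is placed inside $X$ by Dvoretzky's theorem, and the resulting maps are pasted on disjoint caps. We give complete proofs, in which a pair of shears takes the place of their tubular neighborhoods. Let $c=1/100$.

\begin{lemma}\label{Lem.fold}
For all $m\in\N$ and $R>0$ there are $q\in\N$ and a homeomorphism $\xi\mapsto(p(\xi),z(\xi))$ from $\R^{m+q}$ onto $\R^m\times\R^q$ with the following property. If $|p(\xi)|\leq R$ and $|z(\xi)|\leq c$, then $|\xi|\leq2$ and
\[|p(\xi)-p(\xi')|+|z(\xi)-z(\xi')|\leq7|\xi-\xi'|\ \text{ whenever }\ |\xi-\xi'|\leq c.\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of $\R^2$-valued square integrable functions for the standard Gaussian measure on $\R^m$, and let $\gamma(p)=(\cos\langle\cdot,p\rangle,\sin\langle\cdot,p\rangle)\in\mathcal H$. Then $\langle\gamma(p),\gamma(p')\rangle=e^{-|p-p'|^2/2}$, and the derivatives in any unit direction $\theta$ satisfy $|\partial_\theta\gamma|=1$ and $|\partial_\theta^2\gamma|=\sqrt3$. For $v\in\mathcal H$, let $g_v(p)=\langle v,\gamma(p)\rangle$.

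Suppose that $|v-\gamma(p_0)|\leq1/20$. If $|p-p_0|\geq1/2$, then
\[g_v(p)\leq e^{-1/8}+\tfrac1{20}<\tfrac{19}{20}\leq g_v(p_0),\]
and if $|p-p_0|\leq1/2$, then
\[\partial_\theta^2g_v(p)\leq-\tfrac34e^{-1/8}+\tfrac{\sqrt3}{20}<-\tfrac12.\]
So $g_v$ has a unique global maximizer $\rho(v)$, and $|\rho(v)-p_0|<1/2$. If also $|v'-\gamma(p_0)|\leq1/20$, then this concavity estimate gives
\[\tfrac12|\rho(v)-\rho(v')|\leq|\nabla g_v(\rho(v'))|=|\nabla g_{v-v'}(\rho(v'))|\leq|v-v'|.\]
Thus $\rho$ is $2$-Lipschitz on each ball of radius $1/20$ centered at a point of $\gamma(\R^m)$.

By compactness, there is a finite rank orthogonal projection $P$ with $|P\gamma(p)-\gamma(p)|\leq c$ for $|p|\leq R$. Identify its range with $\R^q$. The map $\rho$ is continuous on the compact set
\[Q=\{v\in\R^q\mid|v-\gamma(p)|\leq3c\text{ for some }|p|\leq R\}.\]
Let $\bar\rho\colon\R^q\to\R^m$ be a continuous extension of $\rho_{\restriction Q}$. For $\xi=(s,v)\in\R^m\times\R^q$, define
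\[p(\xi)=s+\bar\rho(v)\quad\text{and}\quad z(\xi)=v-P\gamma(p(\xi)).\]
This is a homeomorphism, with inverse given by $v=z+P\gamma(p)$ and $s=p-\bar\rho(v)$. Suppose that $p=p(\xi)$ and $z=z(\xi)$ satisfy $|p|\leq R$ and $|z|\leq c$. Then $|v-\gamma(p)|\leq2c$, so $|s|=|p-\rho(v)|<1/2$ and $|\xi|\leq2$. If $\xi'=(s',v')$ is within $c$ of $\xi$, then $|v'-\gamma(p)|\leq3c$. Hence $|p(\xi')-p|\leq3|\xi-\xi'|$ and, as $\gamma$ is $1$-Lipschitz, $|z(\xi')-z|\leq4|\xi-\xi'|$.
\end{proof}

Let $(e_i)_i$ be the standard basis of $\ell_2$, and identify $\ell_2^d$ with the span of $e_1,\ldots,e_d$.

\begin{proposition}\label{Prop.bump}
There is $C_3$ such that every nonzero finite dimensional $Y\subseteq X$ is properly contained in a subspace $W\subseteq X$ of some finite dimension $N$ which admits a map $\Lambda\colon W\to S_{\ell_2^{N+1}}$ with the following properties: $\Lambda$ is $1/2$-H\"older with constant $C_3$, it equals $e_1$ outside $\frac1{20}B_W$, and its extension to the sphere $W\cup\{\infty\}$ has degree $\pm1$.
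\end{proposition}

\begin{proof}
Take $\Phi$, $m$, and $R$ from Proposition \ref{Prop.key}, apply Lemma \ref{Lem.fold}, and let $N=\dim Y+m+q$. The map
\[\widetilde\Phi\colon Y\times\R^{m+q}\to\R^N,\qquad\widetilde\Phi(x,\xi)=\big(\Phi(x,p(\xi)),z(\xi)/c\big),\]
has degree $\pm1$. Define $\kappa\colon\R^N\to S_{\ell_2^{N+1}}$ by $\kappa(u)=(-\cos\pi|u|,\frac{\sin\pi|u|}{|u|}u)$ for $|u|\leq1$, with $\kappa(0)=-e_1$, and by $\kappa(u)=e_1$ for $|u|\geq1$. It is $\pi$-Lipschitz and maps the open unit ball homeomorphically onto the complement of $e_1$. Let $\Lambda_0=\kappa\circ\widetilde\Phi$.

If $\Lambda_0(x,\xi)\neq e_1$, then $\|x\|<1$, $|p(\xi)|\leq R$, and $|z(\xi)|\leq c$. By Lemma \ref{Lem.fold}, we then have $|\xi|\leq2$ and
\[|\Lambda_0(x,\xi)-\Lambda_0(x',\xi')|\leq\pi\big(C_2\|x-x'\|^{1/2}+7|\xi-\xi'|/c\big)\ \text{ whenever }\ |\xi-\xi'|\leq c.\]
As $|\Lambda_0|=1$, it follows that $\Lambda_0$ is $1/2$-H\"older for the norm $\|x\|+|\xi|$, with a constant depending only on $C_2$. Its degree on the one point compactification, computed over the point $-e_1$, is $\pm\deg\widetilde\Phi=\pm1$.

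Choose finitely many norm one functionals whose maximal modulus is at least $\|x\|/2$ at each $x\in Y$, and let $Z$ be their common kernel in $X$. Then $\|x\|\leq2\|x+x'\|$ for $x\in Y$ and $x'\in Z$. By Dvoretzky's theorem, there is a linear map $J\colon\R^{m+q}\to Z$ with $|\xi|\leq\|J\xi\|\leq2|\xi|$. Let $W=Y\oplus J(\R^{m+q})$. For $w=x+J\xi$, we have $\|x\|+|\xi|\leq5\|w\|$, and $\|w\|\leq5$ if $\Lambda_0(x,\xi)\neq e_1$. So $\Lambda(w)=\Lambda_0(100x,100\xi)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm.Banach}]
Finite dimensional spaces satisfy all four conditions, so assume that $X$ is infinite dimensional. The implication \ref{i.H}$\Rightarrow$\ref{i.rat} is trivial.

\smallskip
\ref{i.rat}$\Rightarrow$\ref{i.weak}. This is the argument of \cite{BGLMPS,CCW}. Let $F$, $(X_j)_j$, and $(H_j)_j$ witness rational Property (H), and suppose that $(\varphi_n)_n$ is a weak embedding of $(k,h)$-expanders. Moving its values by at most $1$, we may assume that each $\varphi_n$ takes values in some $X_j$ with $\dim X_j\geq2$. The map $G(x)=\min\{\|x\|,1\}F(x/\|x\|)$, with $G(0)=0$, is uniformly continuous on $X$. So there is $r>0$ such that $\cD(G(a+\varphi_n/r))\leq h/4$ for all $a\in X$ and all $n$. Fix $n$ and the corresponding $j$. The map
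\[a\in X_j\mapsto\E\,G(a+\varphi_n/r)\in H_j\]
is uniformly close to $F(a/\|a\|)$ on large spheres. As $F_{\restriction S_{X_j}}$ is not null-homotopic, this map vanishes at some $a$. By \eqref{PI}, $\E|G(a+\varphi_n/r)|\leq1/2$. Hence $\varphi_n$ sends at least half of the vertices into $B(-ra,r)$. For large $n$, this is a contradiction.

\smallskip
\ref{i.weak}$\Leftrightarrow$\ref{i.PI}. Along a weak embedding, $\cD(\varphi_n)$ is bounded and $\cA(\varphi_n)\to\infty$, so \ref{i.PI} implies \ref{i.weak}. Conversely, let $f$ be a nonconstant map on a $(k,h)$-expander, scaled so that $\cD(f)=1$. Let $\mu$ be the image of the uniform measure under $f$, and let $h|V|w(x,y)$ be the number of ordered pairs of adjacent vertices which are sent to $(x,y)$. Lemma \ref{Lem.weights} gives $\cA(f)\leq D(1+2k/h)$.

\smallskip
\ref{i.weak}$\Rightarrow$\ref{i.H}. Let $(x_j)_{j\geq1}$ be a dense sequence of nonzero vectors in $X$, and let $X_0=\{0\}$. Given $X_{j-1}$, apply Proposition \ref{Prop.bump} to $X_{j-1}+\R x_j$ to get $W_j$ and $\Lambda_j$. As $W_j$ is finite dimensional, there are $u_j\in S_X$ and $u_j^*\in S_{X^*}$ with $u_j^*(u_j)=1$ and $u_j^*=0$ on $W_j$. Let
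\[X_j=W_j\oplus\R u_j,\quad d_j=\dim X_j,\quad H_j=\ell_2^{d_j},\quad O_j=\{x\in S_X\mid\|x-u_j\|<1/4\}.\]
The unions of the $X_j$'s and of the $H_j$'s are dense in $X$ and $\ell_2$, and $d_j\geq d_{j-1}+2$. Since $\dist(u_j,X_{j-1})=1$, the cap $O_j$ misses $X_{j-1}$, and distinct caps are at distance at least $1/2$.

The chart $x\mapsto x/u_j^*(x)-u_j$ is a homeomorphism from $\{x\in S_{X_j}\mid u_j^*(x)>0\}$ onto $W_j$, and it is $6$-Lipschitz on $O_j\cap X_j$. Let $F_j\colon S_{X_j}\to S_{H_j}$ be the composition of this chart with $\Lambda_j$, extended by the value $e_1$. Then $F_j$ has degree $\pm1$, and $F_j(x)\neq e_1$ only if $\|x-u_j\|\leq1/10$. Put also $F_j=e_1$ on $S_X\setminus O_j$. The resulting map is $1/2$-H\"older with constant $\max\{\sqrt6C_3,6\}$. By Minty's theorem, followed by the metric projection onto the unit ball, it extends to a map $F_j\colon S_X\to B_{H_j}$ with the same constant. Define $F\colon S_X\to S_{\ell_2}$ by
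\[F(x)=\begin{cases}F_j(x)+\sqrt{1-|F_j(x)|^2}\,e_{d_j+1},&x\in O_j,\\ e_1,&x\notin\bigcup_jO_j.\end{cases}\]
The expressions in the first line are equi-uniformly continuous on $S_X$, and the $j$-th one equals $e_1$ off $O_j$. As the caps are uniformly separated, $F$ is uniformly continuous.

Fix $j$. On $O_j\cap X_j$, we have $F=F_j$. The rest of $S_{X_j}$ meets only caps $O_i$ with $i<j$, so both $F$ and $F_j$ send it into $\ell_2^{d_j-1}$. Hence $F(S_{X_j})\subseteq S_{H_j}$, and the restrictions of $F$ and $F_j$ to $S_{X_j}$ agree on an open set containing all preimages of $e_{d_j}$ under either of them. They therefore have the same degree, which is $1$ for a suitable orientation of $X_j$.
\end{proof}

\section{Proof of Theorem \ref{Thm.metric}}

By Theorem \ref{Thm.Banach}, we need to embed a metric space without expanders into a Banach space without expanders. The difficulty is that taking linear combinations could create new expanders. We use a norm on finitely supported functions which is a sum over scales, and whose terms are almost Hilbertian on well separated pieces.

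Let $M$ be a metric space which does not weakly contain expanders. For $r>0$ and $z\in M$, let $\psi_{z,r}(x)=(1-d(x,z)/r)_+$. We view a finitely supported $a\colon M\to\R$ as a signed measure, with variation $|a|$, and define the seminorm
\[N_r(a)=\sup_Z\Big(\sum_{z\in Z}\langle a,\psi_{z,r}\rangle^2\Big)^{1/2},\]
where $Z$ ranges over the finite subsets of $M$ which are \emph{$2r$-separated}, i.e., whose distinct points are at distance at least $2r$. For such $Z$, the functions $\psi_{z,r}$ have disjoint supports. Therefore
\begin{equation}\label{Eq.Nr}
N_r(a)\leq\|a\|_1,\qquad N_r(\delta_x)=1,\qquad N_r(\delta_x-\delta_y)\leq2d(x,y)/r,
\end{equation}
and $N_r(\delta_x-\delta_y)\geq1$ if $d(x,y)\geq r$.

\begin{lemma}\label{Lem.orth}
Let $\cP$ be a partition of a finite set containing the support of $a$. Let $I(a)$ be the sum of $|a(x)a(y)|$ over all ordered pairs $(x,y)$ such that $d(x,y)\leq4r$ and $x,y$ lie in different pieces. Then
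\[\Big|N_r(a)^2-\sum_{P\in\cP}N_r(1_Pa)^2\Big|\leq3I(a).\]
\end{lemma}

\begin{proof}
Write $t(z)=\langle a,\psi_{z,r}\rangle$ and $t(P,z)=\langle1_Pa,\psi_{z,r}\rangle$. Then $t(z)=\sum_Pt(P,z)$ and $|t(P,z)|\leq|a|(P\cap B(z,r))$. If $Z$ is $2r$-separated, expanding the squares gives
\[\sum_{z\in Z}t(z)^2\leq\sum_P\sum_{z\in Z}t(P,z)^2+I(a)\leq\sum_PN_r(1_Pa)^2+I(a).\]

For the other direction, choose a finite $2r$-separated set $Z_P$ for each $P$. List the pairs $(P,z)$ with $z\in Z_P$ as $(P_i,z_i)_i$, in such a way that the numbers $t_i=t(P_i,z_i)$ have nonincreasing moduli. The sets $A_i=P_i\cap B(z_i,r)$ are pairwise disjoint. Discard the index $i$ if $d(z_i,z_l)<2r$ for some $l<i$. In this case $P_l\neq P_i$, all pairs in $A_i\times A_l$ are counted in $I(a)$, and $t_i^2\leq|t_it_l|\leq|a|(A_i)\,|a|(A_l)$. So the discarded indices contribute at most $I(a)$ to $\sum_it_i^2$. The remaining centers are distinct and $2r$-separated, and for them
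\[t_i^2\leq t(z_i)^2+2|t_i|\,|t(z_i)-t_i|\leq t(z_i)^2+2|a|(A_i)\,|a|(B(z_i,r)\setminus P_i).\]
So they contribute at most $N_r(a)^2+2I(a)$. Now take the supremum over the sets $Z_P$.
\end{proof}

The next lemma is the only place in the construction where the hypothesis on $M$ is used.

\begin{lemma}\label{Lem.part}
For all $r\geq1$ and $\eta\in(0,1)$ there is $\Delta(r,\eta)<\infty$ with the following property. Let $\nu$ be a probability measure with finite support $\Omega\subseteq M$, and let $w\colon\Omega\times\Omega\to[0,\infty)$ be symmetric, with $\sum_yw(x,y)\leq\nu(x)$ for all $x$ and $w(x,y)=0$ if $d(x,y)>r$. Then $\Omega$ has a partition such that the ordered pairs lying in different pieces have total weight at most $\eta$, and every piece $P$ with $\nu(P)>\eta$ has diameter at most $\Delta(r,\eta)$.
\end{lemma}

\begin{proof}
Let $l=1+\log_2(1/\eta)$ and $\tau=\eta/(4l)$. Start with the trivial partition. As long as some piece of measure greater than $\eta$ is a disjoint union $A\sqcup B$ with $w(A\times B)<\tau\min\{\nu(A),\nu(B)\}$, split it. A point can be on the side of smaller measure at most $l$ times, since the measure of its piece is at least halved each time. So, when the process stops, the separated ordered pairs have total weight at most $2\tau l=\eta/2$.

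Let $P$ be a resulting piece with $\nu(P)>\eta$. Lemma \ref{Lem.weights} applies to the restrictions to $P$ of $\nu/\nu(P)$ and $w/(\tau\nu(P))$, with $K=r/\tau$. Hence there is $x_P\in P$ with $\int_Pd(x,x_P)\,d\nu(x)\leq D(K)\nu(P)$. The points of $P$ farther than $4D(K)/\eta$ from $x_P$ have measure at most $\eta\nu(P)/4$. Turning them into singletons, for all such $P$, separates an additional weight of at most $\eta/2$. So $\Delta(r,\eta)=8D(K)/\eta$ works.
\end{proof}

\begin{proposition}\label{Prop.linear}
If $M$ is separable, then it coarsely embeds into a separable Banach space $X$ such that every map $f$ from a $(k,h)$-expander to $X$, for any $k$ and $h$, satisfies
\begin{equation}\label{Eq.univ}
\cA(f)\leq14(1+2/h)^2\,\cD(f).
\end{equation}
\end{proposition}

\begin{proof}
Passing to a maximal $1$-separated subset, we may assume that $M$ is countable and $1$-separated. Let $\Delta_0=1$ and, for $j\geq1$, define inductively
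\[\lambda_j=2^{j+3},\quad\cR_j=\{\lambda_j^{3i}\Delta_{j-1}\mid1\leq i\leq32^j\},\quad\Delta_j=\max\{\Delta_{j-1},\Delta(4\max\cR_j,4^{-j})\}.\]
Let $X$ be the completion of the space of finitely supported $a\colon M\to\R$ with $\sum_xa(x)=0$ under the norm
\[\|a\|=\|a\|_1+\sum_{j\geq1}\frac1{|\cR_j|}\sum_{r\in\cR_j}N_r(a).\]
By \eqref{Eq.Nr} and the line following it, this is finite and
\[|\{j\mid\max\cR_j\leq d(x,y)\}|\leq\|\delta_x-\delta_y\|\leq3d(x,y).\]
So, for any fixed $o\in M$, the map $x\mapsto\delta_x-\delta_o$ is a coarse embedding of $M$ into $X$.

It suffices to prove \eqref{Eq.univ} for a nonzero $f$ on a $(k,h)$-expander $(V,E)$ with $\E f=0$ and with finitely supported values. Let $\mathcal F$ be the list consisting of the vectors $f(v)$, one for each vertex, and the vectors $f(u)-f(v)$, one for each edge. For a function $\theta$ on $\mathcal F$, write $\mathbb M\theta=|V|^{-1}\sum_{a\in\mathcal F}\theta(a)$. For a seminorm $N$, let $\cD_N(f)$ be $\cD(f)$ computed with $N$, and let
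\[\df(N)=\E N(f)-\tfrac2h\cD_N(f).\]
With $c_h=1+2/h$, any two seminorms satisfy
\begin{equation}\label{Eq.def}
\df(N)\leq\df(N')+c_h\,\mathbb M|N-N'|.
\end{equation}
Scale $f$ so that $\nu=|V|^{-1}\sum_{a\in\mathcal F}|a|$ is a probability measure, and let $\Omega$ be its support. By \eqref{PI} in $\ell_1$,
\begin{equation}\label{Eq.l1}
\df(\|\cdot\|_1)\leq0\quad\text{and}\quad1=\E\|f\|_1+\cD_{\|\cdot\|_1}(f)\leq c_h\cD(f).
\end{equation}
Our goal is to bound $\df(\|\cdot\|)$ by a constant.

For each $j\geq1$, define $w_j$ on $\Omega\times\Omega$ by
\[w_j(x,y)=\frac1{|V|}\sum_{a\in\mathcal F,\ a\neq0}\frac{|a(x)a(y)|}{\|a\|_1}\quad\text{if }d(x,y)\leq4\max\cR_j,\]
and by $w_j(x,y)=0$ otherwise. Let $\cP_j$ be the partition given by Lemma \ref{Lem.part} for $\nu$, $w_j$, and $\eta=4^{-j}$. Call $P\in\cP_j$ \emph{heavy} if $\nu(P)>4^{-j}$ and \emph{light} otherwise. Let $T_j$ be the union of the heavy pieces of $\cP_j$, and let $T_{<j}=\bigcup_{i<j}T_i$.

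Fix $j$. The set $T_{<j}$ is a union of fewer than $4^j$ sets of diameter at most $\Delta_{j-1}$. Pick a point in each of them, and call $r\in\cR_j$ \emph{bad} if the distance between two of these points lies in $[r/\lambda_j,\lambda_jr]$. These intervals are disjoint and there are fewer than $16^j$ distances, so at most a proportion $2^{-j}$ of $\cR_j$ is bad. For bad $r$, we only use that $\df(N_r)\leq\E\|f\|_1\leq1$.

Suppose now that $r\in\cR_j$ is not bad. Since $\Delta_{j-1}\leq r/\lambda_j$, the distance between two points of $T_{<j}$ is either at most $3r/\lambda_j$ or greater than $4r$. So $T_j\cap T_{<j}$ splits into clusters $Q$ of diameter at most $3r/\lambda_j$ which are more than $4r$ apart. Consider the seminorm
\[N'(a)=\Big(\sum_Qa(Q)^2+\sum_{P\in\cP_j\text{ light}}N_r(1_Pa)^2\Big)^{1/2}.\]
We show that $N'$ has a small defect, and then that it is close to $N_r$.

Define a Hilbert space valued map on $V$ by
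\[g(v)=\Big(\big(f(v)(Q)\big)_Q,\ \big(N_r(1_Pf(v))\big)_{P\text{ light}}\Big).\]
Then $|g(v)|=N'(f(v))$ and $|g(u)-g(v)|\leq N'(f(u)-f(v))$. The coordinates indexed by clusters have mean zero, and $\E N_r(1_Pf)\leq\nu(P)$. So $|\E g|^2\leq\sum_{P\text{ light}}\nu(P)^2\leq4^{-j}$, and \eqref{PI} applied to $g$ gives
\begin{equation}\label{Eq.Nprime}
\df(N')\leq2^{-j}.
\end{equation}

Let $a\in\mathcal F$, and let $I(a)$ be as in Lemma \ref{Lem.orth} for the partition of $\Omega$ into $T_j$ and the light pieces of $\cP_j$. By that lemma, $N_r(a)$ differs from
\[\Big(N_r(1_{T_j}a)^2+\sum_{P\text{ light}}N_r(1_Pa)^2\Big)^{1/2}\]
by at most $\sqrt{3I(a)}$. Replacing $T_j$ by $T_j\cap T_{<j}$ changes this expression by at most $|a|(T_j\setminus T_{<j})$. As the clusters are more than $4r$ apart, Lemma \ref{Lem.orth} also gives $N_r(1_{T_j\cap T_{<j}}a)^2=\sum_QN_r(1_Qa)^2$. Finally, for $x_Q\in Q$, \eqref{Eq.Nr} gives
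\[\big|N_r(1_Qa)-|a(Q)|\big|\leq N_r\Big(\sum_{x\in Q}a(x)(\delta_x-\delta_{x_Q})\Big)\leq\frac6{\lambda_j}|a|(Q)\leq2^{-j}|a|(Q).\]
Altogether,
\[|N_r(a)-N'(a)|\leq\sqrt{3I(a)}+|a|(T_j\setminus T_{<j})+2^{-j}\|a\|_1.\]
By the Cauchy--Schwarz inequality and the choice of $\cP_j$, with the convention $0/0=0$,
\[\mathbb M\sqrt I\leq\big(\mathbb M\|\cdot\|_1\big)^{1/2}\big(\mathbb M(I/\|\cdot\|_1)\big)^{1/2}\leq2^{-j}.\]
Hence $\mathbb M|N_r-N'|\leq3\cdot2^{-j}+\nu(T_j\setminus T_{<j})$. Combining this with \eqref{Eq.def} and \eqref{Eq.Nprime}, and including the bad scales, we get
\[\frac1{|\cR_j|}\sum_{r\in\cR_j}\df(N_r)\leq2\cdot2^{-j}+c_h\big(3\cdot2^{-j}+\nu(T_j\setminus T_{<j})\big).\]
The sets $T_j\setminus T_{<j}$ are pairwise disjoint. Summing over $j$ and using \eqref{Eq.l1}, we conclude that
\[\E\|f\|-\tfrac2h\cD(f)=\df(\|\cdot\|)\leq2+4c_h\leq6c_h^2\,\cD(f).\]
Since $\cA(f)\leq2\E\|f\|$, this proves \eqref{Eq.univ}.
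\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm.metric}]
If the metric space does not weakly contain expanders, then the Banach space given by Proposition \ref{Prop.linear} has Property (H) by Theorem \ref{Thm.Banach}. If it weakly contains expanders, then so does every Banach space into which it coarsely embeds, and such a space fails Property (H) by the same theorem.
\end{proof}

\section{Proofs of the Remaining Corollaries}

\begin{proof}[Proof of Corollary \ref{Cor.Perm}]
We use Theorem \ref{Thm.Banach} throughout. Condition \ref{i.PI} passes from $Y$ to $X$ in case \ref{c.local}, and condition \ref{i.weak} does in case \ref{c.coarse}.

In case \ref{c.sphere}, let $f\colon S_X\to Y$ be a uniform embedding. Like every uniformly continuous map on a unit sphere, it is bounded. Suppose that $(\varphi_n)_n$ is a weak embedding into $X$, translated so that $\E\varphi_n=0$. Then $\E\|\varphi_n\|\to\infty$, so the maps $\psi_n=\varphi_n/\E\|\varphi_n\|$ satisfy $\cD(\psi_n)\to0$ and $\cA(\psi_n)\geq1$. By \eqref{PI}, $\E\big|\|\psi_n\|-1\big|\to0$. Hence there are $\theta_n\colon V_n\to S_X$ with $\E\|\theta_n-\psi_n\|\to0$. As the degrees are bounded, $\cD(\theta_n)\to0$, while $\liminf_n\cA(\theta_n)\geq1$. Since $f$ is bounded and uniformly continuous, $\cD(f\circ\theta_n)\to0$, and so $\cA(f\circ\theta_n)\to0$ by \ref{i.PI} for $Y$. Since $f^{-1}$ is also bounded and uniformly continuous, $\cA(\theta_n)\to0$, a contradiction.

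In case \ref{c.three}, let $C$ work in \ref{i.PI} for both $Y$ and $X/Y$, and let $f\colon V\to X$ be a map on a $(k,h)$-expander with $\E f=0$. Then $\E\,\dist(f,Y)\leq C\cD(f)$, so there is $g\colon V\to Y$ with $\E\|f-g\|\leq2C\cD(f)$. Hence $\cD(g)\leq(1+2kC)\cD(f)$ and $\cA(f)\leq C\cD(g)+4C\cD(f)$. So $X$ satisfies \ref{i.PI}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor.Univ}]
Consider the finite dimensional spaces which satisfy \eqref{Eq.univ} for all $k$ and $h$, and let $(Y_n)_n$ be a sequence of them which is dense, in each dimension, for the Banach--Mazur distance. Let $U_1=(\bigoplus_nY_n)_{\ell_1}$ and $U=(\bigoplus_nY_n)_{\ell_2}$. Summing over the coordinates, we see that $U_1$ satisfies \eqref{Eq.univ}. The Mazur map $(y_n)_n\mapsto(\|y_n\|y_n)_n$ from $S_U$ onto $S_{U_1}$ is Lipschitz and has a $1/2$-H\"older inverse. So the reflexive space $U$ has Property (H), by Theorem \ref{Thm.Banach} and Corollary \ref{Cor.Perm}\ref{c.sphere}.

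If $M$ is locally finite and does not weakly contain expanders, then Proposition \ref{Prop.linear} shows that its finite subsets coarsely embed into $U$ with common functions $\rho_\pm$. By a theorem of Ostrovskii \cite{Os}, a locally finite metric space with this property coarsely embeds into $U$.

For the second assertion, we use two known results. By \cite{AGS}, there are finite connected $4$-regular graphs $G_n$, with girths $g_n\to\infty$, which equi-coarsely embed into a Hilbert space. By \cite{MSS}, every $4$-regular graph has a signing whose signed adjacency matrix has all eigenvalues at most $2\sqrt3$. Equivalently, $G_n$ has a double cover $(\widetilde V_n,\widetilde E_n)$, with deck involution $\iota$, such that
\begin{equation}\label{Eq.odd}
\sum_{\{u,v\}\in\widetilde E_n}|\zeta(u)-\zeta(v)|^2\geq(4-2\sqrt3)\sum_{v\in\widetilde V_n}|\zeta(v)|^2
\end{equation}
for all $\zeta\colon\widetilde V_n\to\ell_2$ with $\zeta\circ\iota=-\zeta$. In particular, the cover is connected. A geodesic from $v$ to $\iota v$ projects to a closed walk without backtracking, so $d(v,\iota v)\geq g_n$.

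Choose a base vertex in each cover and join consecutive base vertices by an edge. This gives a connected graph $M$ of bounded degree which contains each cover isometrically. Let $M'$ be obtained in the same way from the $G_n$'s and the projected base vertices. Then $M'$ coarsely embeds into a Hilbert space: embed the $G_n$'s into mutually orthogonal subspaces, sending the base vertices to $0$, and add the index $n$ as one more coordinate. So $M'$ does not weakly contain expanders. The projection $M\to M'$ is $1$-Lipschitz, and the preimages of balls of a given radius have uniformly bounded cardinality. So $M$ does not weakly contain expanders either, and there is a coarse embedding $\varphi\colon M\to U$.

For large $n$ and $v\in\widetilde V_n$, let
\[\theta(v)=\frac{\varphi(v)-\varphi(\iota v)}{\|\varphi(v)-\varphi(\iota v)\|}\in S_U.\]
Then $\theta\circ\iota=-\theta$, and $\|\theta(u)-\theta(v)\|\leq4\rho_+(1)/\rho_-(g_n)\to0$ for adjacent $u,v\in\widetilde V_n$. If $f\colon S_U\to\ell_2$ is uniformly continuous, then \eqref{Eq.odd}, applied to $\zeta(v)=f(\theta(v))-f(-\theta(v))$, shows that $\min_{v\in\widetilde V_n}|\zeta(v)|\to0$, as desired.
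\end{proof}

\subsection{Disclaimer on originality of the work}
The new contributions are the implication \ref{i.weak}$\Rightarrow$\ref{i.H} of Theorem \ref{Thm.Banach}, whose core is Proposition \ref{Prop.key}, and the construction in Proposition \ref{Prop.linear}. As indicated in the text, the implication \ref{i.rat}$\Rightarrow$\ref{i.weak} comes from \cite{BGLMPS,CCW}, Lemma \ref{Lem.dual} is a variant of the duality in \cite{Na14,Na21}, and the passage from Proposition \ref{Prop.key} to Property (H) follows the strategy of \cite{CWZ}. The proof of Lemma \ref{Lem.weights} combines the degree reduction of \cite{PY} with a standard pruning argument. Partitions obtained from nonlinear spectral gaps by repeated sparse cuts, as in Lemma \ref{Lem.part}, appear in \cite{ANNRW}. A different norm on finitely supported measures, also written as a sum over scales, is used in \cite{CL}. The proof of Corollary \ref{Cor.Perm}\ref{c.sphere} adapts the argument of \cite{Oz}, and the double covers in the proof of Corollary \ref{Cor.Univ} are modeled on the relative expanders of \cite{AT15}.

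\subsection{AI usage disclaimer}
This paper was written by an AI system. Its proofs have not been checked in a proof assistant.

\end{document}
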